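\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}

\title[A geometric condition for global regularity]{A geometric condition for compactness and global regularity of the $\overline{\partial}$-Neumann operator}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that only analytic discs whose radius is at least of order $(\log 1/\delta)^{-1/2}$, where $\delta$ is the distance from the center to the boundary, can obstruct compactness or global regularity of the $\db$-Neumann operator. If there are no such discs, the operator is compact, and the exponent $1/2$ is optimal. If there are, the commutator condition of Boas and Straube is needed only in their directions. The main tool converts a lower bound for the Kobayashi metric of an arbitrary pseudoconvex domain into a plurisubharmonic function with large Hessian.
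\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a bounded pseudoconvex domain in $\C^n$. The $\db$-Neumann operator $N_q$ inverts $\db\db^*+\db^*\db$ on square integrable $(0,q)$-forms. When $b\Omega$ is smooth, $N_q$ is called \emph{globally regular} if it preserves smoothness up to the boundary, and \emph{exactly regular} if it is bounded on every Sobolev space $W^s$, $s\geq0$. The second property implies the first, and both fail on the worm domains \cite{Barrett,Christ}. For background we refer to \cite{StraubeBook}.

There are two classical routes to exact regularity. One passes through compactness of $N_q$ \cite{KN}. Compactness follows from Catlin's property $(P)$ \cite{Catlin84,Sibony87}, and from McNeal's variant \cite{McNeal}, in which the plurisubharmonic functions with large Hessians have self-bounded gradients instead of being bounded. The other route, due to Boas and Straube \cite{BS91,BS93}, uses vector fields that almost commute with $\db$. Straube \cite{Straube08} united the two in a single condition; see \cite{Harrington,DM,LS} for later developments. He stressed that his condition is potential theoretic, and he suggested that a theory of compactness multipliers should lie behind it. The geometric condition that he extracted from it is a requirement on all Levi null directions at all points of infinite type.

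The natural geometric obstructions are analytic discs in or near the boundary. In one direction their role is well understood. Bounded plurisubharmonic functions with large Hessians force such discs to be small \cite{Sibony81,Cho}, and so do sufficiently strong estimates for the $\db$-Neumann problem \cite{Catlin83,KZ12}. Conversely, geometry determines compactness on convex domains \cite{FS98} and on domains of bounded intrinsic geometry \cite{Zimmer}. For general domains no qualitative statement of this kind is true. Matheos found a domain with no disc in the boundary and noncompact $N_1$ (see \cite{FS01}), and recent examples show that compactness implies neither the absence of discs \cite{WYZ} nor property $(P)$ \cite{WYZ,Yuan}. What remains is a quantitative question: is there a rate of shrinking of the discs that forces regularity on \emph{every} pseudoconvex domain?

We show that there is, and we find the rate. If the discs centered at distance $\delta$ from the boundary have radius $o((\log1/\delta)^{-1/2})$, then $N_q$ is compact for all $q\geq1$. The boundary need only be Lipschitz, and the exponent is optimal even for smooth domains in $\C^2$. On a general smooth domain, the larger discs single out a subspace of the Levi null space at each boundary point. Every $(1,0)$-form that vanishes on these subspaces is a compactness multiplier, and the vector field condition has to be checked only on them. Both results rest on a theorem about arbitrary pseudoconvex open sets, which reverses the classical passage from plurisubharmonic functions to the Kobayashi metric at the cost of one logarithm.

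The proof adapts several ideas from other contexts. Testing a dual positive current against the solution of a Monge--Amp\`ere equation, by means of the Cauchy--Schwarz inequality, is Popovici's method for bigness of cohomology classes \cite{Popovici}. We replace that solution by holomorphic functions as in Demailly's approximation theorem \cite{Demailly92}, and we cut out curves with them. On these curves we use a local form of the inequality between genus and degree in a hyperbolic manifold \cite{Demailly97}. The summation over dyadic level sets follows Maz'ya's proof of the capacitary inequality.

Section 2 contains the statements and some comments. In section 3 we estimate mixed Monge--Amp\`ere masses in terms of the radii of discs, and in section 4 we use this estimate to construct plurisubharmonic functions. Section 5 applies these functions to the $\db$-Neumann problem. The example that shows sharpness is in section 6.

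\section{A geometric condition for global regularity}

Throughout, $n\geq2$, $\D$ is the unit disc, $B$ is the unit ball of $\C^n$, and $d(z)$ is the distance from $z$ to $b\Omega$. We write $H_u(X)=\sum u_{z_j\overline{z}_k}X_j\overline{X}_k$ for the complex Hessian. A \emph{disc in $\Omega$} is a holomorphic map $\gamma:\D\to\Omega$. Its \emph{radius} is $|\gamma'(0)|$ and its \emph{depth} is $d(\gamma(0))$. Let $\kappa_\Omega(\delta)$ be the supremum of the radii of the discs of depth less than $\delta$. Thus $1/\kappa_\Omega(\delta)$ is the infimum of the Kobayashi metric on unit vectors over $\{d<\delta\}$.

Consider the pairs $(p,X)\in b\Omega\times bB$ for which there are discs $\gamma_j$ in $\Omega$ with
\begin{equation}\label{dirs}
\gamma_j(0)\to p,\qquad \frac{\gamma_j'(0)}{|\gamma_j'(0)|}\to X,\qquad
\liminf_{j\to\infty}|\gamma_j'(0)|^2\log\frac{1}{d(\gamma_j(0))}>0 .
\end{equation}
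Let $\mathcal{C}$ be the closure of the set of these pairs, and let $V_p$ be the complex span of $\{X:(p,X)\in\mathcal{C}\}$. Put $\Sigma_q=\{p\in b\Omega:\dim V_p\geq q\}$.

\begin{theorem}\label{main}
Let $\Omega$ be a smooth bounded pseudoconvex domain in $\C^n$ with defining function $\rho$, and let $1\leq q\leq n$.

\emph{(a)} If $\Sigma_q$ is empty, then $N_q$ is compact.

\emph{(b)} Suppose there is a constant $C$ such that for every $\epsilon>0$ some defining function $\rho_\epsilon$ satisfies $1/C<|\nabla\rho_\epsilon|<C$ on $b\Omega$ and
\begin{equation}\label{cond}
\Big|\sum_{j,k}\frac{\partial^2\rho_\epsilon}{\partial z_j\partial\overline{z}_k}(p)\,X_j\,\frac{\partial\rho}{\partial z_k}(p)\Big|\leq\epsilon|X|,\qquad p\in\Sigma_q,\ X\in V_p .
\end{equation}
Then $N_q$ is exactly regular.
\end{theorem}

We first compare $V_p$ with the Levi null space. If $\gamma$ has depth $\delta$, then $\rho\circ\gamma$ is negative, is at least $-C\delta$ at the origin, and is bounded in $C^4(\frac12\D)$ independently of $\gamma$. Taylor's formula on the circle of radius $\delta^{1/2}$, and its average over the circle of radius $\delta^{1/4}$, give
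\begin{equation}\label{levi}
|\partial\rho(\gamma'(0))|\leq C\delta^{1/2},\qquad H_\rho(\gamma'(0))\leq C\delta^{1/2}.
\end{equation}
Hence $V_p$ consists of complex tangential Levi null vectors. Near a point of finite type, the radii of discs are bounded by a positive power of their depth \cite{Cho}, so $V_p=0$ there. The vector field condition of \cite{BS93} yields \eqref{cond} for all Levi null vectors at all points of infinite type \cite[section 5]{Straube08}. So Theorem \ref{main} contains that condition, and with it the case of a plurisubharmonic defining function. However, $V_p$ can vanish everywhere although the points of infinite type have positive measure; see section 6.

For compactness, smoothness of the boundary is not needed, and a single sequence of depths is enough.

\begin{theorem}\label{lip}
Let $\Omega$ be a bounded pseudoconvex domain whose boundary is locally the graph of a Lipschitz function.

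\emph{(a)} If $\liminf_{\delta\to0}\kappa_\Omega(\delta)\sqrt{\log(1/\delta)}=0$, then $N_q$ is compact for $1\leq q\leq n$.

\emph{(b)} If $\liminf_{\delta\to0}\kappa_\Omega(\delta)\log(1/\delta)=0$, then $b\Omega$ has property $(P)$.

\emph{(c)} There is a smooth bounded pseudoconvex domain in $\C^2$ on which $N_1$ is not compact, although for all small $\delta$
\[
\kappa_\Omega(\delta)\leq C(\log 1/\delta)^{-1/2}(\log\log 1/\delta)^{3/2}.
\]
\end{theorem}

Recall that $(P)$ asks, for each $M$, for a smooth function $\lambda$ near $b\Omega$ with $0\leq\lambda\leq1$ and $H_\lambda(X)\geq M|X|^2$ on $b\Omega$. Since $\kappa_\Omega$ is nondecreasing, the hypothesis of (b) holds when $\int_0\kappa_\Omega(t)\,dt/t<\infty$. In particular, every pseudoconvex Goldilocks domain in the sense of \cite{BZ} with Lipschitz boundary has property $(P)$.

Following \cite{McNeal}, we say that $\psi$ has \emph{self-bounded gradient} if $|\partial\psi(X)|^2\leq H_\psi(X)$ for all $X$. This class of functions is closed under convex combinations and under mollification. The next theorem is the source of the other two. It makes no assumption on the boundary.

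\begin{theorem}\label{weights}
Let $0<a<1$. There are constants $C=C(n)$ and $\delta_0=\delta_0(n,a)>0$ with the following property. Let $\Omega\subsetneq\C^n$ be a pseudoconvex open set, and let $\beta$ be a Hermitian form with constant coefficients, $0\leq\beta(X)\leq|X|^2$. Let $0<\delta<\delta_0$, $L=\log(1/\delta)$, $\delta\leq\kappa\leq1$ and $0\leq\eta\leq1$. Assume that
\begin{equation}\label{hyp}
\beta(\gamma'(0))\leq\kappa^2+\eta^2|\gamma'(0)|^2
\end{equation}
for every holomorphic $\gamma:\D\to\Omega\cap B$ with $d(\gamma(0))<\delta^a$. Then on
\[
G_0=\{z\in\Omega:|z|<2/3,\ d(z)>2\delta/3\}
\]
there is a smooth function $\psi$ with self-bounded gradient such that $0\leq\psi\leq6L$ and
\[
\beta\leq C(\kappa^2L+\eta^2)\,H_\psi\quad\text{on}\quad K=\{z\in\Omega:|z|\leq1/2,\ \delta\leq d(z)\leq\delta L\}.
\]
\end{theorem}

\underline{\emph{Remark 1}:} Take $\beta(X)=|X|^2$ and $\eta=0$. Then $\psi/6L$ takes values in $[0,1]$, and its Hessian is at least $c(\kappa L)^{-2}$ on $K$. Lemma \ref{shift} below moves this bound to a boundary strip. Such families of functions are the standard input for estimates with a gain \cite{Catlin87,Straube97,KZ10}. We do not pursue this here.
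\smallskip

\underline{\emph{Remark 2}:} Our conditions are sufficient but not necessary, and they do not contain $(P)$. For example, the hypersurface $\operatorname{Re}z_2+\exp(-e^{1/|z_1|})=0$ has $(P)$ near the origin, while $V_0\neq0$. Part (c) of Theorem \ref{lip} shows that the exponent in (a) is optimal, and hence that $L$ in $\kappa^2L$ cannot be replaced by a smaller power of $L$. We do not know the optimal exponent in (b), nor the threshold for global regularity alone.

\section{Monge--Amp\`ere masses and the Poincar\'e metric of curves}

In this section and the next, the hypotheses of Theorem \ref{weights} are in force, $\delta$ is small in terms of $n$ and $a$, and constants depend only on $n$. We set $dd^c=\frac{i}{2\pi}\partial\db$ and $\omega=dd^c|z|^2$. Hermitian forms are identified with $(1,1)$-forms so that $H_u$ corresponds to $dd^cu$.

We first replace $\Omega$ by a smooth open set. By Oka's lemma, the function
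\[
|z|^2+\max\{\log(\delta/d(z)),\ 20|z|^2-15\}
\]
is plurisubharmonic on $\Omega$. Mollify it at scale $\delta/1000$ on $\{d>\delta/100\}$, subtract a regular value that lies in $(2,3)$, and call the result $\varrho$. Then $G=\{\varrho<0\}$ is a finite union of smooth strictly pseudoconvex domains, and
\begin{equation}\label{G}
\{z\in\Omega:|z|\leq3/4,\ d\geq\delta/2\}\subset G,\qquad \overline{G}\subset\{z\in\Omega\cap B: d>\delta/21\}.
\end{equation}
On $\overline G$ we have $dd^c\varrho\geq\omega$, $\varrho\geq-18$ and $|\nabla\varrho|\leq C/\delta$. Let $K_1$ be the closed $\delta/6$-neighborhood of $K$.

We use the comparison principle of Bedford and Taylor \cite{BT} in the following form. Let $u_1,u_2$ be continuous and plurisubharmonic on an open set in which $U=\{u_1<u_2\}$ is relatively compact. Then
\[
\int_U(dd^cu_2)^n\leq\int_U(dd^cu_1)^n,\qquad
\int_U\beta\wedge(dd^cu_2)^{n-1}\leq\int_U\beta\wedge(dd^cu_1)^{n-1}.
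\]
The second inequality has the same proof as the first, since $\beta$ is closed and positive.

\begin{lemma}\label{mass}
Let $w_0\in C^\infty(\overline G)$ be plurisubharmonic, with $w_0=0$ on $bG$ and $|\nabla w_0|\leq\delta^{-2n-7}$. Put $A=K_1\cap\{-2\leq w_0<-1\}$. Then
\[
\int_{A}\beta\wedge(dd^cw_0)^{n-1}\leq C(\kappa^2L+\eta^2)\int_{\{w_0<-1/5\}}(dd^cw_0)^n+C\kappa^2\delta^{3n+3}.
\]
\end{lemma}

\emph{Proof}: Put $w=\max(w_0,-4)$, $G_1=\{w<-1/10\}$ and $h=\delta^{2n+8}$. Let $m=C_1L$, where $C_1\geq3n+3$ will be chosen in terms of $n$.

\emph{Step 1: approximation of $w$.} The constants in this step do not depend on $C_1$. Each ball of radius $4h$ centered in $\overline{G}_1$ lies in $G$, and $mw$ oscillates by less than $1$ on it. For $x\in\overline G_1$, the Ohsawa--Takegoshi theorem \cite{OT} gives a holomorphic function $s_x$ on $G$ with
\[
s_x(x)=e^{mw(x)/2},\qquad\int_G|s_x|^2e^{-mw}\leq C.
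\]
By the mean value and Cauchy inequalities,
\[
|s_x|+h|\nabla s_x|\leq Ch^{-n}e^{mw/2}
\]
within distance $h$ of $\overline G_1$. In particular, $|s_x|^2\geq e^{mw}/C$ on the ball of radius $ch^{n+1}$ about $x$. Cover $\overline G_1$ by $k\leq\delta^{-C}$ of these balls, and let $s_1,\dots,s_k$ be the corresponding functions. Let $s_0$ be the constant $e^{-2m}$, and set
\[
\Phi=(s_0,\dots,s_k),\qquad \phi=\frac1m\log|\Phi|^2 .
\]
Then $e^{mw}/C\leq|\Phi|^2\leq\delta^{-C}e^{mw}$ and $|\nabla\Phi|\leq\delta^{-C}$ on $G_1$. We fix $C_1$ so large that on $G_1$
\begin{equation}\label{approx}
|\phi-w|\leq\tfrac1{100},\qquad |\nabla\Phi|\leq e^m,\qquad k+1\leq e^m,\qquad h\geq e^{-m}.
\end{equation}
Since $|\Phi|\geq e^{-2m}$ and $\phi<0$, it follows that
\begin{equation}\label{crude}
dd^ce^\phi\leq Ce^{6m}\omega\quad\text{on }G_1 .
\end{equation}

\emph{Step 2: two comparisons.} The function
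\[
\tau=\frac{5}{(1-a)L}\log\frac{\delta}{d}
\]
is continuous and plurisubharmonic. It satisfies $\tau\leq1/100$ on $G$ and $\tau\geq-1/100$ on $K_1$, and $\tau>-5$ exactly where $d<\delta^a$. Let
\[
U=\{z\in G_1:\ 2\phi+3/4<w+\tau\}.
\]
By \eqref{approx}, $A\subset U$. On $U$ we have $w<\tau-0.73$, and therefore $\phi<-0.7$ and $\tau>-4$. Thus $U$ is relatively compact in $G_1$, and $d<\delta^a$ on $U$. As $w=w_0$ near $A$, the comparison principle gives
\begin{equation}\label{comp1}
\int_A\beta\wedge(dd^cw_0)^{n-1}\leq\int_U\beta\wedge(dd^c(w+\tau))^{n-1}\leq2^{n-1}\int_U\beta\wedge(dd^c\phi)^{n-1}.
\end{equation}

Next let $Y=\{z\in G_1:\phi\leq-0.6\}$. This is a compact subset of $G_1$, and
\[
Y\subset\{z\in G_1:10w_0+3<e^\phi\}\subset\{w_0<-1/5\}.
\]
We have $dd^c\phi\leq e^5dd^ce^\phi$. The comparison principle on the middle set therefore gives
\begin{equation}\label{comp2}
\int_Ydd^ce^\phi\wedge(dd^c\phi)^{n-1}\leq C\int_{\{w_0<-1/5\}}(dd^cw_0)^n .
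\end{equation}
Finally, let $\chi=\chi_0(\phi)$, where $\chi_0$ is a fixed smooth nonnegative function that equals $1$ on $(-\infty,-0.7]$ and $0$ on $[-0.6,\infty)$. Then $\chi=1$ on $U$, the support of $\chi$ lies in $Y$, and
\begin{equation}\label{cut}
\pm dd^c\chi\leq C\,dd^ce^\phi .
\end{equation}

\emph{Step 3: random curves.} Choose $c^1,\dots,c^{n-1}$ independently and uniformly in the unit ball of $\C^{k+1}$, and write $\E$ for the expectation. Put $S_i=\sum_jc^i_js_j$ and
\[
Z=\{z\in G_1:S_1=\dots=S_{n-1}=0\}.
\]
By Crofton's formula, the mean of the current of integration over $Z$ is
\begin{equation}\label{crofton}
\E[Z]=(dd^c\log|\Phi|^2)^{n-1}=m^{n-1}(dd^c\phi)^{n-1}.
\end{equation}
Let $W$ be the holomorphic vector field whose components are the signed maximal minors of the Jacobian matrix of $S=(S_1,\dots,S_{n-1})$, and let $J=|W|$. Then $WS_i=0$ for all $i$, and $J\leq e^{(n-1)m}$ on $G_1$. The field $W$ does not depend on the coefficients $c^i_0$ of the constant $s_0$. By Sard's theorem, almost surely $J>0$ on $Z$, and $Z$ is a smooth curve. Fix such a curve.

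For $z\in Z$, let $\pi:\D\to Z$ be the universal covering of the component of $z$, with $\pi(0)=z$, and put $R(z)=|\pi'(0)|$. This is the largest radius of a disc in $Z$ centered at $z$, and $\omega_P=R^{-2}\omega|_Z$ is the Poincar\'e metric. Applying \eqref{hyp} to $\pi$, we obtain
\begin{equation}\label{poinc}
\beta\leq\kappa^2\omega_P+\eta^2\omega\quad\text{on }Z\cap U .
\end{equation}

The metric $\omega_P$ has the global potential $P=\log(J^2/R^2)$. Indeed, along a covering map $\pi$ we have $W=g\pi'$ with $g$ holomorphic and zero free, and $R\circ\pi=|\pi'|(1-|\zeta|^2)$. Hence $P\circ\pi=\log|g|^2-2\log(1-|\zeta|^2)$, so that
\[
dd^cP=2\omega_P .
\]
We now bound $P$. Since $Z\subset B$, we have $R\leq1$. If $z\in Z\cap Y$, then the ball of radius $h$ about $z$ lies in $G_1$. The complex flow of $W$ through $z$ therefore exists for times $|\zeta|<he^{-(n-1)m}$, and it stays in $Z$. This gives $R(z)\geq J(z)e^{-nm}$. Thus $\log J^2\leq P\leq2nm$ on $Z\cap Y$. Let $T=\log J^{-2}$ where $0<J<e^{-(6n+1)m}$, and $T=0$ elsewhere. Then $|P|\leq Cm+T$ on $Z\cap Y$. By \eqref{poinc}, Stokes' theorem and \eqref{cut},
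\begin{equation}\label{onecurve}
\begin{split}
\int_{Z\cap U}\beta&\leq\int_Z\chi\,(\kappa^2\omega_P+\eta^2\omega)
=\int_Z\big(\tfrac12\kappa^2P+\eta^2|z|^2\big)\,dd^c\chi\\
&\leq C\int_{Z\cap Y}(\kappa^2m+\eta^2+\kappa^2T)\,dd^ce^\phi .
\end{split}
\end{equation}

The term with $T$ is negligible on average. Write $S_i=c_0^ie^{-2m}+S_i'$. The density of $c^i$ is at most $(k+1)/\pi$ times the product of Lebesgue measure in $c^i_0$ and the uniform probability in the remaining coordinates. Integrate first over all $c_0^i\in\C$, and use the coarea formula for the map $S'$, whose real Jacobian is $J^2$. Since $TJ^2\leq e^{-(6n+1)m}$, we get
\[
\E\int_ZT\,\omega\leq C\big((k+1)e^{4m}\big)^{n-1}\sup TJ^2\leq Ce^{5(n-1)m-(6n+1)m}.
\]
By \eqref{crude}, $\E\int_ZT\,dd^ce^\phi\leq Ce^{-m}\leq C\delta^{3n+3}$. Taking expectations in \eqref{onecurve} and using \eqref{crofton} on both sides gives
\[
\int_U\beta\wedge(dd^c\phi)^{n-1}\leq C(\kappa^2m+\eta^2)\int_Ydd^ce^\phi\wedge(dd^c\phi)^{n-1}+C\kappa^2\delta^{3n+3}.
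\]
Together with \eqref{comp1} and \eqref{comp2}, this proves the lemma. $\Box$

\section{Proof of Theorem \ref{weights}}

We may assume that $K$ is not empty. Let $\mathcal S$ be the convex set of smooth functions on $G_0$ that have self-bounded gradient and take values in $[0,6L]$. Let $M>0$, and suppose that no $\psi\in\mathcal S$ satisfies $H_\psi>M\beta$ on $K$. It suffices to prove that then
\begin{equation}\label{goal}
1\leq CM(\kappa^2L+\eta^2).
\end{equation}

In the space of continuous Hermitian forms on $K$, the convex set $\{H_\psi:\psi\in\mathcal S\}$ misses the open convex set of forms that are strictly greater than $M\beta$. By the Hahn--Banach theorem, there is a nonzero measure $\Theta_0$ on $K$, with values in the positive semidefinite matrices, such that
\[
\int\langle H_\psi,\Theta_0\rangle\leq M\int\langle\beta,\Theta_0\rangle,\qquad\psi\in\mathcal S .
\]
The choice $\psi=|z|^2$ shows that the right side is positive, so we may normalize $\int\langle\beta,\Theta_0\rangle=1$. Let $\Theta$ be the mollification of $\Theta_0$ at scale $\delta/6$ with a radial kernel. It is smooth and supported in $K_1$. The function $\mu_0=\langle\beta,\Theta\rangle$ is the mollification of a probability measure, so
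\[
\int\mu_0=1,\qquad \mu_0+\delta|\nabla\mu_0|\leq C\delta^{-2n}.
\]
Suppose that $\psi$ is smooth on $G$, has self-bounded gradient, and takes values in $[0,6L]$. By \eqref{G}, its mollification belongs to $\mathcal S$. Hence
\begin{equation}\label{dual}
\int\langle H_\psi,\Theta\rangle\leq M .
\end{equation}

We construct such a $\psi$ from $\mu=\mu_0+1$. Put $\sigma=\delta^2$ and solve
\begin{equation}\label{MA}
\det H_v=\frac{\mu}{\sigma-v}\ \text{ in }G,\qquad v=0\ \text{ on }bG .
\end{equation}
By \cite[Theorem 1.1]{CKNS}, on a smooth strictly pseudoconvex domain the equation $\det H_v=F(z,v)$ has a strictly plurisubharmonic solution $v\in C^\infty(\overline G)$ with zero boundary values, provided $F$ is smooth, positive, and nondecreasing in $v$. This applies to \eqref{MA} after the right side is modified for $v>0$, which is harmless because $v\leq0$.

Let $\Lambda=(\max\mu/\sigma)^{1/n}\leq C\delta^{-3}$. Since $\det H_{\Lambda\varrho}\geq\det H_v$, we have $\Lambda\varrho\leq v\leq0$. Thus $|v|\leq C\delta^{-3}$ on $G$, and $|\nabla v|\leq C\delta^{-4}$ on $bG$. If $D$ is a real unit vector, differentiating \eqref{MA} gives
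\[
\operatorname{tr}(H_v^{-1}H_{Dv})=D\log\mu+\frac{Dv}{\sigma-v}.
\]
At an interior maximum of $Dv$ the left side is nonpositive, so $Dv\leq(\sigma-v)|\nabla\log\mu|$ there. Altogether,
\begin{equation}\label{vbounds}
|v|\leq C\delta^{-3},\qquad|\nabla v|\leq C\delta^{-2n-4}\qquad\text{on }\overline G .
\end{equation}

Now take $\psi=\log(\sigma+\max|v|)-\log(\sigma-v)$. Then $0\leq\psi\leq6L$ and
\[
H_\psi=\frac{H_v}{\sigma-v}+|\partial\psi|^2,
\]
so \eqref{dual} applies to $\psi$. With $b=\operatorname{tr}(H_v^{-1}\beta)$ we have $\beta\leq bH_v$, and hence $\mu_0\leq b(\sigma-v)\langle H_\psi,\Theta\rangle$. The Cauchy--Schwarz inequality, \eqref{dual} and \eqref{MA} give
\begin{equation}\label{CS}
\begin{split}
1=\Big(\int\mu_0\Big)^2&\leq\int\langle H_\psi,\Theta\rangle\cdot\int_{K_1}b\,(\sigma-v)\,\mu_0\\
&\leq CM\int_{K_1}(\sigma-v)^2\,\beta\wedge(dd^cv)^{n-1}.
\end{split}
\end{equation}

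We split the last integral according to the size of $v$. Near $\{v\geq-\sigma\}$ we may replace $v$ by $\max(v,-2\sigma)$. Cover $K_1$ by $C\delta^{-2n}$ balls of radius $\delta/16$ centered in $K_1$; their doubles lie in $G$. On each of them the Chern--Levine--Nirenberg inequality bounds the mass of $\omega\wedge(dd^c\max(v,-2\sigma))^{n-1}$ by $C\sigma^{n-1}\delta^2$. So $\{v\geq-\sigma\}$ contributes at most $C\sigma^{n+1}\delta^{2-2n}=C\delta^4\leq C\kappa^2$.

The rest of $K_1$ is covered by the sets $\{-2t\leq v<-t\}$, where $t=2^j\sigma$, $j\geq0$, and $t\leq C\delta^{-3}$. By \eqref{vbounds}, Lemma \ref{mass} applies to $w_0=v/t$. The set with parameter $t$ therefore contributes at most
\[
C(\kappa^2L+\eta^2)\,t\int_{\{v<-t/5\}}(dd^cv)^n+C\kappa^2\delta^{3n+3}t^{n+1}.
\]
The second terms add up to at most $C\kappa^2$. At a given point, the values of $t$ with $t<5|v|$ add up to at most $10|v|$. Also, by \eqref{MA},
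\[
\int_G|v|\,(dd^cv)^n\leq C\int_G\mu\leq C .
\]
Thus the last integral in \eqref{CS} is at most $C(\kappa^2L+\eta^2)$. This proves \eqref{goal}, and with it Theorem \ref{weights}. $\Box$

\section{Compactness multipliers and the proofs of Theorems \ref{main} and \ref{lip}}

We first move the functions of Theorem \ref{weights} to the boundary. Let $\Omega$ be bounded and pseudoconvex with Lipschitz boundary. There is an $r_0\in(0,1)$ such that for $p\in b\Omega$ and $r<r_0$, the following holds in the dilated coordinates $(z-p)/r$. For some vector $\nu$ and all small $\delta$, the points $z+\delta\nu$ with $z\in\overline\Omega\cap B$ lie in $\Omega$ and satisfy $d(z+\delta\nu)\geq\delta$. In these coordinates, put $\Omega_p=\Omega\cap\{|z|<2/5\}$.

\begin{lemma}\label{shift}
Suppose that the hypotheses of Theorem \ref{weights} hold in the dilated coordinates, and that $\delta$ is small. Then there is a smooth function $\psi$ near $\overline{\Omega}_p$ with self-bounded gradient, $0\leq\psi\leq4L$ and $H_\psi(X)\geq|X|^2/2$, such that $\beta\leq C(n)(\kappa^2L+\eta^2)H_\psi$ on $\overline\Omega_p\cap\{d\leq\delta\}$.
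\end{lemma}

\emph{Proof}: Translation by $\delta\nu$ maps $\overline\Omega_p$ into $G_0$, and it maps $\overline\Omega_p\cap\{d\leq\delta\}$ into $K$. Compose the function from Theorem \ref{weights} with this translation, and average the result with $|z|^2$. $\Box$
\smallskip

For a $(0,q)$-form $f$ and a $(1,0)$-form $\theta=\sum\theta_jdz_j$, put
\[
\iota_\theta f=\sideset{}{'}\sum_{|I|=q-1}\sum_j\theta_jf_{jI}\,d\overline z_I,\qquad
H_\psi(f)=\sideset{}{'}\sum_{|I|=q-1}\sum_{j,k}\psi_{z_j\overline z_k}f_{jI}\overline{f_{kI}} .
\]
Thus $\iota_\theta$ is the pointwise adjoint of $u\mapsto\overline\theta\wedge u$. Let $|g|_\psi$ be the pointwise norm dual to $H_\psi(\cdot)^{1/2}$, and let $\|g\|_\psi^2=\int_{\Omega_p}|g|_\psi^2$. If $|\theta(X)|^2\leq t^2H_\psi(X)$ for all $X$ at some point, then at that point
\begin{equation}\label{wedge}
|\overline\theta\wedge u|_\psi\leq t\,|u|\qquad\text{for all forms }u .
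\end{equation}

\begin{lemma}\label{DF}
Let $\psi$ be as in Lemma \ref{shift}. Let $f\in\dom(\db^*)$ be a $(0,q)$-form on $\Omega$ supported in $\{|z|\leq1/3\}$, and let $g\in\dom(\db)$ be a $(0,q)$-form on $\Omega_p$. Then, with an absolute constant $C$,
\[
|(f,g)|\leq C\big(\|g\|_\psi+\|\db g\|_\psi\big)\big(\|f\|+\|\db^*f\|\big).
\]
\end{lemma}

\emph{Proof}: We recall the Donnelly--Fefferman estimate, with the proof from \cite{BC}. Let $g_0$ be a $\db$-closed form of positive degree on $\Omega_p$, and let $y$ be the solution of $\db y=g_0$ of minimal norm in $L^2(e^{-\psi})$. Then $e^\psi y$ is orthogonal to $\ker\db$ in $L^2(e^{-2\psi})$. H\"ormander's estimate with weight $2\psi$ (in the form of \cite[Th\'eor\`eme 4.1]{Demailly82}) gives
\[
\|y\|^2\leq\tfrac12\|g_0+\db\psi\wedge y\|_\psi^2 .
\]
By \eqref{wedge} with $\theta=\partial\psi$ and $t=1$, we conclude that $\|y\|\leq3\|g_0\|_\psi$.

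Use this twice. First solve $\db g_1=\db g$ with $\|g_1\|\leq3\|\db g\|_\psi$, taking $g_1=0$ if $q=n$. Then solve $\db y=g-g_1$ with $\|y\|\leq3(\|g\|_\psi+\sqrt2\|g_1\|)$. Because of the support of $f$, we have $(f,g)=(\db^*f,y)+(f,g_1)$. $\Box$
\smallskip

Write $Q(f)=\|\db f\|^2+\|\db^*f\|^2$. We will use the basic estimate $\|f\|^2\leq C_\Omega Q(f)$. For $\Omega'\Subset\Omega$, interior ellipticity also gives
\begin{equation}\label{interior}
\|f\|_{\Omega'}^2\leq\epsilon Q(f)+C_{\epsilon,\Omega'}\|f\|_{-1}^2 .
\end{equation}
Recall that $N_q$ is compact if $\|f\|^2\leq\epsilon Q(f)+C_\epsilon\|f\|_{-1}^2$ for every $\epsilon>0$; see \cite[Chapter 4]{StraubeBook}.
\smallskip

\emph{Proof of Theorem \ref{lip}, parts (a) and (b)}: Fix $r<r_0$, and cover $b\Omega$ by finitely many balls $B(p_l,r/4)$ with $p_l\in b\Omega$. Let $\delta_j\to0$ be a sequence along which the lower limit is attained. At each $p_l$, apply Lemma \ref{shift} with
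\[
\beta(X)=|X|^2,\quad a=\tfrac12,\quad\eta=0,\quad\delta=\delta_j^2,\quad\kappa=\max\{\delta,\kappa_\Omega(\delta_j)/r\}.
\]

In case (b), the functions $\psi/4L$ take values in $[0,1]$, and their Hessians on $b\Omega\cap\overline{\Omega}_{p_l}$ are at least $c(\kappa L)^{-2}\to\infty$. A finite union of compact sets with property $(P)$ has $(P)$ \cite{Sibony87}. This proves (b).

In case (a), $t_j=\kappa\sqrt L\to0$, and $|g|_\psi\leq Ct_j|g|$ on $\Omega_{p_l}\cap\{d\leq\delta\}$. Let $f\in\dom(\db)\cap\dom(\db^*)$ be supported in $\{|z|\leq1/3,\ d\leq\delta\}$. Lemma \ref{DF} with $g=f$ gives $\|f\|^2\leq Ct_j(Q(f)+\|f\|^2)$. For general $f$, apply this to $\chi_l\zeta f$. Here $\chi_l$ is a fixed cutoff function that equals $1$ on $B(p_l,r/4)$, and $\zeta$ equals $1$ near $b\Omega$ and is supported in a sufficiently thin strip. Derivatives of $\zeta$ produce only interior terms, so
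\[
\|f\|^2\leq Ct_jQ(f)+C_j\|f\|_{\Omega_j'}^2,\qquad\Omega_j'\Subset\Omega,
\]
with $C$ independent of $j$. By \eqref{interior}, $N_q$ is compact. $\Box$
\smallskip

Theorem \ref{main} follows from a geometric bound for multipliers. For a continuous $(1,0)$-form $\theta$ on $\overline\Omega$, set
\[
|\theta|_V=\sup\{|\theta_p(X)|:p\in\Sigma_q,\ X\in V_p,\ |X|\leq1\},
\]
with $|\theta|_V=0$ if $\Sigma_q$ is empty.

\begin{proposition}\label{mult}
Let $\Omega$ be a smooth bounded pseudoconvex domain. There is a constant $C_\Omega$ such that for every such $\theta$ and every $\epsilon>0$,
\[
\|\iota_\theta f\|^2\leq(C_\Omega|\theta|_V^2+\epsilon)\,Q(f)+C_{\epsilon,\theta}\|f\|_{-1}^2,\qquad f\in C^\infty_{(0,q)}(\overline\Omega)\cap\dom(\db^*).
\]
\end{proposition}

\emph{Proof}: Let $\Gamma=\max|\theta|$, and fix $\eta\in(0,1)$. For $p\in b\Omega$, let $\ell^1,\dots,\ell^s$ be an orthonormal basis of the constant $(1,0)$-forms that annihilate $V_p$. If $\dim V_p\geq q$, then $\theta_p$ differs from a combination of the $\ell^i$ by a form of length at most $|\theta|_V$. If $\dim V_p<q$, then $s>n-q$, and so $|f|^2\leq\sum_i|\iota_{\ell^i}f|^2$. In both cases there is a neighborhood $U_p$ of $p$ on which
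\begin{equation}\label{pointwise}
|\iota_\theta f|^2\leq(2|\theta|_V^2+\eta)|f|^2+2\Gamma^2\sum_i|\iota_{\ell^i}f|^2 .
\end{equation}
Since $\mathcal C$ is compact, we may shrink $U_p$ so that
\begin{equation}\label{near}
|\ell^i(X)|<\eta\qquad\text{whenever }(p',X)\in\mathcal C,\ p'\in U_p .
\end{equation}
Choose $r<r_0$ so small that every closed ball of radius $r$ centered on $b\Omega$ lies in some $U_p$. Let $\{p_l\}$ be a maximal $r/8$-separated subset of $b\Omega$. The balls $B(p_l,r/4)$ cover $b\Omega$, and the overlap of the balls $B(p_l,r)$ is bounded in terms of $n$. To each $l$ attach the forms $\ell^i$ of one $U_p$ that contains $\overline{B(p_l,r)}$.

Fix $l$ and one of these forms $\ell$, and pass to the dilated coordinates at $p_l$. For all small $\delta$, every disc in $\Omega\cap B$ of depth less than $\delta^{1/2}$ satisfies
\[
|\ell(\gamma'(0))|^2\leq\eta^2/L+\eta^2|\gamma'(0)|^2 .
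\]
Otherwise a sequence of discs violating this inequality would have a subsequence satisfying \eqref{dirs} with $|\ell(X)|\geq\eta$, contrary to \eqref{near}. Apply Lemma \ref{shift} with $\beta=|\ell|^2$, $a=1/2$ and $\kappa=\eta/\sqrt L$. It gives a function $\psi$ with $|\ell(X)|^2\leq C\eta^2H_\psi(X)$ on $\Omega_{p_l}\cap\{d\leq\delta\}$. Here and in the rest of the proof, $C$ depends only on $n$.

Suppose that $f$ is supported in $\{|z|\leq1/3,\ d\leq\delta\}$, and put $u=\iota_\ell f$ and $g=\overline\ell\wedge u$. The Kohn--Morrey formula bounds the $\overline z$-derivatives of the coefficients of $f$ by $Q(f)^{1/2}$. Hence $\|\db u\|^2\leq CQ(f)$. Since $\db g=-\overline\ell\wedge\db u$, \eqref{wedge} gives
\[
\|g\|_\psi+\|\db g\|_\psi\leq C\eta\big(\|f\|+Q(f)^{1/2}\big).
\]
Now $(f,g)=\|u\|^2$. We apply Lemma \ref{DF} and return to the original coordinates, obtaining
\begin{equation}\label{local}
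\|\iota_\ell f\|^2\leq C\eta\,\big(r^2Q(f)+\|f\|^2\big).
\end{equation}

For general $f$, apply \eqref{local} to $\chi_l\zeta f$. Here $\chi_l=1$ on $B(p_l,r/4)$, its support lies in $B(p_l,r/3)$, and $|\nabla\chi_l|\leq C/r$. The function $\zeta$ equals $1$ near $b\Omega$, and is supported in a strip that is thin enough for all of the finitely many pairs $(l,\ell)$. The factor $r^2$ in \eqref{local} compensates for the derivatives of $\chi_l$. Summing with bounded overlap and using \eqref{pointwise}, we find
\[
\|\iota_\theta f\|^2\leq(2|\theta|_V^2+\eta)\|f\|^2+C\Gamma^2\eta\,\big(Q(f)+\|f\|^2\big)+C_{\eta,\theta}\|f\|^2_{\Omega'}
\]
for some $\Omega'\Subset\Omega$. Choose $\eta$ small in terms of $\epsilon$ and $\Gamma$, and use the basic estimate and \eqref{interior}. $\Box$
\smallskip

\emph{Proof of Theorem \ref{main}}: For (a), apply Proposition \ref{mult} to $\theta=dz_j$, and use $\sum_j|\iota_{dz_j}f|^2=q|f|^2$. This gives the compactness estimate for smooth forms in $\dom(\db^*)$, and these are dense in the graph norm.

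For (b), set
\[
\theta_\epsilon=\sum_{j,k}\frac{\partial^2\rho_\epsilon}{\partial z_j\partial\overline z_k}\frac{\partial\rho}{\partial z_k}\,dz_j .
\]
Straube's theorem \cite[Theorem 1]{Straube08} states that $N_q$ is exactly regular if, for every $\epsilon>0$, there is a defining function $\rho_\epsilon$ with $1/C<|\nabla\rho_\epsilon|<C$ on $b\Omega$ and
\[
\|\iota_{\theta_\epsilon}f\|^2\leq\epsilon Q(f)+C_\epsilon\|f\|_{-1}^2,\qquad f\in C^\infty_{(0,q)}(\overline\Omega)\cap\dom(\db^*).
\]
By \eqref{cond}, $|\theta_\epsilon|_V\leq\epsilon$. Proposition \ref{mult} therefore gives this inequality with $C_\Omega\epsilon^2+\epsilon$ in place of $\epsilon$. Reindexing the family completes the proof. $\Box$

\section{Sharpness of the exponent}

We prove part (c) of Theorem \ref{lip}. The example is a Hartogs domain over a perforated disc, as in Matheos' construction (see \cite{FS01}). The holes are taken at the critical size familiar from the homogenization of Dirichlet problems \cite{CM}.

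For $k\geq k_0$, let $r_k=\exp(-k^24^k)$, and let $\mathcal G_k$ be the set of points of $2^{-k}(\mathbb Z+i\mathbb Z)$ of modulus less than $3$. Let $g_0$ be a smooth function on $\C$ that is positive on $\D$ and zero elsewhere. The series
\[
g(z)=\sum_{k\geq k_0}r_k^{k-2}\sum_{x\in\mathcal G_k}g_0\big((z-x)/r_k\big)
\]
converges in $C^\infty$. Choose a smooth real $\varphi_1$ on $\C$ with $\Delta\varphi_1=g$. Let $\varphi_0=\chi(-\log(4-|z|^2))$, where $\chi$ is smooth and convex, vanishes on $(-\infty,-\log3]$, has positive derivative elsewhere, and has derivative $1$ for large arguments. Put $\varphi=\varphi_0+\varphi_1$ and
\[
\Omega=\{(z,w)\in\C^2:|z|<2,\ |w|^2<e^{-\varphi(z)}\}.
\]
This domain is smooth, bounded and pseudoconvex. It is strictly pseudoconvex except over the compact set
\[
F=\overline\D\setminus\bigcup_{k\geq k_0}\bigcup_{x\in\mathcal G_k}D(x,r_k),
\]
on which $\Delta\varphi$ vanishes to infinite order.

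We first estimate the radius of a disc $\gamma=(z(\zeta),w(\zeta))$ of depth less than $\delta$. If $|z(0)|\geq3/2$, then \eqref{levi} and strict pseudoconvexity give $|\gamma'(0)|\leq C\delta^{1/4}$. Otherwise, \eqref{levi} gives $|w'(0)|\leq C|z'(0)|+C\delta^{1/2}$, and it remains to bound $z'(0)$. The subharmonic function $\log|w|^2+\varphi\circ z$ is negative on $\D$ and is at least $-C\delta$ at the origin. By Jensen's formula,
\[
\int_{z(\frac12\D)}\Delta\varphi\leq\int_{\frac12\D}\Delta(\varphi\circ z)\leq C\delta .
\]
By Bloch's theorem, $z(\frac12\D)$ contains a disc of radius $c|z'(0)|$. If this radius is at least $2^{1-k}$, that disc contains some $D(x,r_k)$, on which $\Delta\varphi$ has mass at least $cr_k^k$. Hence $|z'(0)|\leq C2^{-k}$ whenever $r_k^k>C\delta$. The largest such $k$ satisfies $k^34^k\approx\log(1/\delta)$. This gives the bound on $\kappa_\Omega(\delta)$ claimed in (c).

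Next we show that $(P)$ fails. Let $\xi_k$ be the continuous function that equals $1$ on the discs $D(x,r_k)$, $x\in\mathcal G_k$, vanishes outside the discs $D(x,2^{-k-1})$, and is harmonic in the annuli between them. Then
\[
\|\nabla\xi_k\|^2\leq\frac{C4^k}{\log(2^{-k-1}/r_k)}\leq\frac{C}{k^2}.
\]
So $\xi=\sup_k\xi_k$ has $W^1$-norm squared at most $C/k_0$. For large $k_0$, the function $u=(1-|z|^2)_+(1-\xi)$ is therefore a nonzero bounded element of $W^1(\C)$ that vanishes outside $F$.

Suppose that $\lambda$ is as in the definition of $(P)$, with Hessian at least $M$. We may assume that $\lambda$ is invariant under rotations of $w$. Put $\lambda_0(z)=\lambda(z,e^{-\varphi(z)/2})$. Since $\Delta\varphi=0$ on $F$, we have there
\[
\Delta\lambda_0=4H_\lambda\big((1,-w\varphi_z)\big)\geq4M .
\]
Integrating $u^2\Delta e^{\lambda_0}$ by parts gives
\[
4M\int u^2\leq\int u^2e^{\lambda_0}\Delta\lambda_0\leq\int e^{\lambda_0}|\nabla u|^2\leq e\int|\nabla u|^2 .
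\]
This is false for large $M$, so $(P)$ fails. Christ and Fu \cite{CF} proved that on a smooth bounded pseudoconvex Hartogs domain in $\C^2$, compactness of $N_1$ is equivalent to $(P)$. Thus $N_1$ is not compact, and the proof of Theorem \ref{lip} is complete. $\Box$
\smallskip

\underline{\emph{Remark 3}:} With $r_k=\exp(-3^k)$ instead, the same estimate for discs gives $\kappa_\Omega(\delta)^2\log(1/\delta)\to0$. Then $V_p=0$ for all $p$. For large $k_0$ the set $F$ still has positive area, so the points of infinite type have positive surface measure.

\begin{thebibliography}{99}

\bibitem{Barrett} D.~Barrett, \emph{Behavior of the Bergman projection on the Diederich--Forn\ae ss worm}, Acta Math. \textbf{168} (1992), 1--10.

\bibitem{BT} E.~Bedford and B.~A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

\bibitem{BC} B.~Berndtsson and Ph.~Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. \textbf{235} (2000), 1--10.

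\bibitem{BZ} G.~Bharali and A.~Zimmer, \emph{Goldilocks domains, a weak notion of visibility, and applications}, Adv. Math. \textbf{310} (2017), 377--425.

\bibitem{BS91} H.~P. Boas and E.~J. Straube, \emph{Sobolev estimates for the $\db$-Neumann operator on domains in $\C^n$ admitting a defining function that is plurisubharmonic on the boundary}, Math. Z. \textbf{206} (1991), 81--88.

\bibitem{BS93} H.~P. Boas and E.~J. Straube, \emph{De Rham cohomology of manifolds containing the points of infinite type, and Sobolev estimates for the $\db$-Neumann problem}, J. Geom. Anal. \textbf{3} (1993), 225--235.

\bibitem{CKNS} L.~Caffarelli, J.~J. Kohn, L.~Nirenberg and J.~Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations II}, Comm. Pure Appl. Math. \textbf{38} (1985), 209--252.

\bibitem{Catlin83} D.~Catlin, \emph{Necessary conditions for subellipticity of the $\db$-Neumann problem}, Ann. of Math. \textbf{117} (1983), 147--171.

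\bibitem{Catlin84} D.~Catlin, \emph{Global regularity of the $\db$-Neumann problem}, Proc. Sympos. Pure Math. \textbf{41} (1984), 39--49.

\bibitem{Catlin87} D.~Catlin, \emph{Subelliptic estimates for the $\db$-Neumann problem on pseudoconvex domains}, Ann. of Math. \textbf{126} (1987), 131--191.

\bibitem{Cho} S.~Cho, \emph{A lower bound on the Kobayashi metric near a point of finite type in $\C^n$}, J. Geom. Anal. \textbf{2} (1992), 317--325.

\bibitem{Christ} M.~Christ, \emph{Global $C^\infty$ irregularity of the $\db$-Neumann problem for worm domains}, J. Amer. Math. Soc. \textbf{9} (1996), 1171--1185.

\bibitem{CF} M.~Christ and S.~Fu, \emph{Compactness in the $\db$-Neumann problem, magnetic Schr\"odinger operators, and the Aharonov--Bohm effect}, Adv. Math. \textbf{197} (2005), 1--40.

\bibitem{CM} D.~Cioranescu and F.~Murat, \emph{A strange term coming from nowhere}, in Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997, 45--93.

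\bibitem{DM} G.~M. Dall'Ara and S.~Mongodi, \emph{The core of the Levi distribution}, J. \'Ec. polytech. Math. \textbf{10} (2023), 1047--1095.

\bibitem{Demailly82} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 457--511.

\bibitem{Demailly92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992), 361--409.

\bibitem{Demailly97} J.-P. Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997), 285--360.

\bibitem{FS98} S.~Fu and E.~J. Straube, \emph{Compactness of the $\db$-Neumann problem on convex domains}, J. Funct. Anal. \textbf{159} (1998), 629--641.

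\bibitem{FS01} S.~Fu and E.~J. Straube, \emph{Compactness in the $\db$-Neumann problem}, in Complex Analysis and Geometry, de Gruyter, 2001, 141--160.

\bibitem{Harrington} P.~S. Harrington, \emph{Global regularity for the $\db$-Neumann operator and bounded plurisubharmonic exhaustion functions}, Adv. Math. \textbf{228} (2011), 2522--2551.

\bibitem{KZ10} T.~V. Khanh and G.~Zampieri, \emph{Regularity of the $\db$-Neumann problem at point of infinite type}, J. Funct. Anal. \textbf{259} (2010), 2760--2775.

\bibitem{KZ12} T.~V. Khanh and G.~Zampieri, \emph{Necessary geometric and analytic conditions for general estimates in the $\db$-Neumann problem}, Invent. Math. \textbf{188} (2012), 729--750.

\bibitem{KN} J.~J. Kohn and L.~Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. \textbf{18} (1965), 443--492.

\bibitem{LS} B.~Liu and E.~J. Straube, \emph{Diederich--Forn\ae ss index and global regularity in the $\db$-Neumann problem: domains with comparable Levi eigenvalues}, arXiv:2207.14197.

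\bibitem{McNeal} J.~D. McNeal, \emph{A sufficient condition for compactness of the $\db$-Neumann operator}, J. Funct. Anal. \textbf{195} (2002), 190--205.

\bibitem{OT} T.~Ohsawa and K.~Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. \textbf{195} (1987), 197--204.

\bibitem{Popovici} D.~Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. \textbf{364} (2016), 649--655.

\bibitem{Sibony81} N.~Sibony, \emph{A class of hyperbolic manifolds}, Ann. of Math. Stud. \textbf{100} (1981), 357--372.

\bibitem{Sibony87} N.~Sibony, \emph{Une classe de domaines pseudoconvexes}, Duke Math. J. \textbf{55} (1987), 299--319.

\bibitem{Straube97} E.~J. Straube, \emph{Plurisubharmonic functions and subellipticity of the $\db$-Neumann problem on non-smooth domains}, Math. Res. Lett. \textbf{4} (1997), 459--467.

\bibitem{Straube08} E.~J. Straube, \emph{A sufficient condition for global regularity of the $\db$-Neumann operator}, Adv. Math. \textbf{217} (2008), 1072--1095; arXiv:math/0510354.

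\bibitem{StraubeBook} E.~J. Straube, \emph{Lectures on the $L^2$-Sobolev Theory of the $\db$-Neumann Problem}, European Mathematical Society, 2010.

\bibitem{WYZ} Q.~Wang, Y.~Yuan and X.~Zhang, \emph{Analytic discs and compactness of the $\db$-Neumann operator}, arXiv:2609.01561.

\bibitem{Yuan} Y.~Yuan, \emph{Compactness of the $\db$-Neumann operator without property $(P)$}, arXiv:2612.33549.

\bibitem{Zimmer} A.~Zimmer, \emph{Compactness of the $\db$-Neumann problem on domains with bounded intrinsic geometry}, J. Funct. Anal. \textbf{281} (2021), 108992.

\end{thebibliography}

\end{document}
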